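\documentclass[10pt,a4paper]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,longtable}

\theoremstyle{plain}
\newtheorem{thmi}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{problem}{Endpoint Problem}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{notation}{Notation}[section]

\newcommand{\G}{\mathbb{G}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\Ha}{\mathcal{H}}
\newcommand{\df}{\mathfrak{d}}
\newcommand{\ex}{\mathfrak{e}}
\newcommand{\av}{\mathfrak{m}}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\dv}{div}

\title{\textsc{David's big pieces theorem for Semmes surfaces\\ in Carnot groups}}
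\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\paragraph*{Abstract}
We prove that in every Carnot group Semmes surfaces have big pieces of intrinsic Lipschitz graphs and satisfy the bilateral weak geometric lemma. The main step is a Carleson estimate for the distance of a finite perimeter set from vertical half-spaces. In a group of step $s$ it holds with every exponent $p>2s$, and in the free groups it fails for $p<2s$. As applications we obtain a strong geometric lemma for $1$-codimensional intrinsic Lipschitz graphs and the quantitative rectifiability of isoperimetric sets.

\section*{Introduction}

A closed set $S\subseteq\R^n$ is called a \emph{Semmes surface} if $\Ha^{n-1}(S\cap B(x,r))\le Cr^{n-1}$ for all balls, and if every ball $B(x,r)$ with $x\in S$ and $r<\diam S$ contains two balls of radius $r/C$ lying in different components of $\R^n\setminus S$. These sets originate in the work of S. Semmes on singular integrals \cite{Sem}. Their structure is described by the following theorem of G. David \cite{Dav}, of which other proofs were given by David and D. Jerison \cite{DJ} and by David and Semmes \cite{DS2}.

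\begin{thmi}\label{th:eu}
If $S\subseteq\R^n$ is a Semmes surface, there are $\alpha,c>0$ such that for any $x\in S$ and $0<r<\diam S$ some $\alpha$-Lipschitz graph $\Gamma$ satisfies $\Ha^{n-1}(S\cap\Gamma\cap B(x,r))\ge cr^{n-1}$.
\end{thmi}

The conclusion, known as \emph{big pieces of Lipschitz graphs}, holds with the same constants in every ball. It is this uniformity that allows one to transfer estimates for singular integrals and harmonic measure from graphs to $S$, and it does not follow from rectifiability.

In Carnot groups the role of Lipschitz graphs is played by the intrinsic Lipschitz graphs of B. Franchi, R. Serapioni and F. Serra Cassano, see \cite{FS}. The corresponding quantitative theory was started in the first Heisenberg group by V. Chousionis, K. F\"assler and T. Orponen \cite{CFO}. Using tools from the work of A. Naor and R. Young \cite{NY1}, F\"assler, Orponen and S. Rigot then proved:

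\begin{thmi}[\cite{FOR}]\label{th:heis}
Semmes surfaces in the Heisenberg groups $\HH^n$ have big pieces of intrinsic Lipschitz graphs.
\end{thmi}

The proof of Theorem \ref{th:heis} depends on the fact that nearly monotone subsets of $\HH^n$ are close to half-spaces \cite{CKN,NY1}. In a general Carnot group this is false: from step $3$ on, even a set with constant horizontal normal need not be a half-space \cite{FSSC,BLD}. The results of \cite{AKL,DLMV} on finite perimeter sets in arbitrary groups, like those of \cite{FSSC} in step $2$, hold almost everywhere and give no scale-invariant bound. To our knowledge, the analogue of Theorem \ref{th:eu} was open even for general groups of step $2$.

\medskip
Our main result settles the problem in all Carnot groups. We write $Q$ for the homogeneous dimension, and $b\beta_S(x,r)$ for the normalised two-sided distance of $S$ from vertical hyperplanes in $B(x,r)$, see Definition \ref{def:semmes}.

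\begin{thmi}\label{th:main}
Let $S$ be a Semmes surface with constant $C_S$ in a Carnot group $\G$. Then for any $x_0\in S$ and $0<R<\diam S$:
\begin{itemize}
\item[(i)] there is an intrinsic $\alpha$-Lipschitz graph $\Gamma$ such that $\Ha^{Q-1}(S\cap\Gamma\cap B(x_0,R))\ge cR^{Q-1}$,
\item[(ii)] for every $\varepsilon>0$ we have
\[
\int_0^R\Ha^{Q-1}\big(\{x\in S\cap B(x_0,R):b\beta_S(x,r)>\varepsilon\}\big)\frac{dr}{r}\le C(\varepsilon)R^{Q-1}.
\]
\end{itemize}
The constants $\alpha,c>0$ and the function $C(\cdot)$ depend only on $\G$ and $C_S$.
\end{thmi}

Property (ii) is the \emph{bilateral weak geometric lemma}. We derive it from an inequality valid for all finite perimeter sets. For a measurable $E\subseteq\G$ let
\[
a_E(x,r):=\inf_H\frac{|(E\triangle H)\cap B(x,r)|}{|B(x,r)|},
\]
where $|\cdot|$ is the Haar measure and $H$ ranges over the vertical half-spaces, $\emptyset$ and $\G$ included.

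\begin{thmi}\label{th:gl}
Let $\G$ be a Carnot group of step $s$. There are $C,b>0$ such that for every set $E\subseteq\G$ of finite perimeter and every $0<\varepsilon<1$:
\begin{equation}\label{eq:weak}
\int_0^\infty|\{x\in\G:a_E(x,r)>\varepsilon\}|\frac{dr}{r^2}\le C\varepsilon^{-2s}\log^b(2/\varepsilon)\Per(E).
\end{equation}
In particular, for every $p>2s$:
\begin{equation}\label{eq:strong}
\int_0^\infty\int_\G a_E(x,r)^p\,dx\,\frac{dr}{r^2}\le C_p\Per(E).
\end{equation}
\end{thmi}

Estimates of this strength were known for intrinsic Lipschitz graphs in Heisenberg groups. There Chousionis, S. Li and Young obtained the exponent $2$ in $\HH^n$, $n\ge2$, and the exponent $4$ in $\HH^1$ \cite{CLY1,CLY2}. The dependence on the step in Theorem \ref{th:gl} cannot be improved:

\begin{thmi}\label{th:sharp}
In a free Carnot group of step $s\ge2$, inequality \eqref{eq:strong} fails for every $0<p<2s$.
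\end{thmi}

\medskip
We now describe the proof. Its last step uses the idea with which A. Merlo proved the Marstrand--Mattila criterion in Carnot groups \cite[\S2.2--2.4]{Mer}, and which he adapted from \cite{DS1,DS2,CFO}. If two balls lie on opposite sides of a set, the horizontal segments joining them must cross it, so the set has a big projection. A big projection in turn restricts the planes that can approximate the set, and this yields a cone condition. In \cite{Mer} flatness is a hypothesis, whereas here we have to prove it. We therefore work first in long thin boxes to obtain flatness, and then use the idea in balls to construct the graphs.

A set $E$ is far from the half-spaces with inner normal $\nu$ when part of $E$ lies \emph{below} part of its complement. We call this an \emph{inversion}. In $\R^n$ and $\HH^n$ an inversion forces the normal to oscillate at the same scale. In higher step it does not, so we must charge it to an oscillation at a larger scale.

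The first step is to measure such oscillations. We lift $E$ to a free group, where stretching $\nu^\perp$ by a factor $L$ defines an automorphism. It turns a ball of radius $r$ into a box of thickness $r$ and length $Lr$. In $\HH^1$ these stretchings were used by Naor and Young \cite{NY2}. We compare the normal of $E$ with the best calibration that is Lipschitz at a given scale. This shows that a box in which the normal is not nearly constant uses up about $L^{-2}$ times its area, out of a budget controlled by $\Per(E)$.

The second step is to follow an inversion through longer and longer boxes of the same thickness. The inversion persists as long as the normal stays nearly constant. By a similar crossing argument $\partial E$ has a big projection in each of these boxes, and this keeps the normals of consecutive boxes aligned.

The third step is to count. For a set with constant normal, the inverted balls fill at most a fraction $CL^{-5/2}$ of a box whose length is $L$ times its thickness. The reason is that the perimeter measure has a non-negative polynomial density along invariant directions, and real zeros of such a polynomial are at least double. We combine this observation with the commutator argument of \cite{AKL} and with Federer's dimension reduction \cite{Fed70}. Since $5/2>2$, the contributions of all lengths can be summed, and Theorem \ref{th:gl} follows.

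The last step is to return to balls. A Semmes surface has big projections by the crossing argument, and it is flat at most scales by Theorem \ref{th:gl}. At those scales we get a cone condition. The remaining scales are handled with a random version of the coding argument of P. Jones \cite{Jo}, which serves the same purpose in \cite{DS2,CFO}.

\section*{Structure of the paper}

Section \ref{s:prel} fixes the setting and reduces Theorem \ref{th:gl} to free groups. Section \ref{s:gl} proves Theorem \ref{th:gl}, and its central result is Proposition \ref{p:chain}. Section \ref{s:semmes} proves Theorem \ref{th:main}. Section \ref{s:end} contains the applications and an open problem. Appendix \ref{a:cn} proves the estimate on sets with constant normal, and does not use Sections \ref{s:gl}--\ref{s:end}. Appendix \ref{a:sharp} proves Theorem \ref{th:sharp}.

\section*{Notation}

\begin{longtable}{c p{0.62\textwidth} l}
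$B(x,r)$ & closed Carnot--Carath\'eodory ball, & \S\ref{ss:carnot}\\
$h_\nu$, $W_\nu$, $P_\nu$ & height in direction $\nu$, its kernel, splitting projection, & \S\ref{ss:cones}\\
$A(\nu,r,L)$ & automorphism defining boxes of thickness $r$ and length $Lr$, & \S\ref{ss:free}\\
$u_{x,A}$ & the function $g\mapsto\chi_E(x\cdot Ag)$, & \S\ref{ss:defect}\\
$\Phi_u$, $\df(u,\nu)$ & flux and defect of $u$, & \S\ref{ss:defect}\\
$\av(p,A)$ & average of $\chi_E$ on a box, & \S\ref{ss:defect}\\
$\xi_R$, $\Delta(r,R)$, $\ex$ & calibration, calibration gap and excess. & \S\ref{ss:cal}
\end{longtable}

The letters $c,C$ denote positive constants that may change from line to line. They depend only on $\G$ unless we say otherwise. Numbered constants keep their value.

\section{Preliminaries}\label{s:prel}

The first three subsections recall standard material. The fourth introduces the boxes used in Section \ref{s:gl}.

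\subsection{Carnot groups}\label{ss:carnot}

Let $\G$ be a Carnot group with Lie algebra $\mathfrak g=V_1\oplus\dots\oplus V_s$ and $\dim V_1\ge2$. We identify $\G$ with $\mathfrak g$ through the exponential map. Thus a vector is also a group element and a left invariant vector field. We denote by $\pi_1$ the projection on $V_1$, by $\delta_r$ the dilations, and we set $Q:=\sum_j j\dim V_j$.

Fix a scalar product on $V_1$. Let $d$ be the Carnot--Carath\'eodory distance, which is geodesic, and let $\|x\|:=d(0,x)$. All balls are closed. For sets, $|\cdot|$ is the outer Haar measure, normalised so that $|B(x,r)|=r^Q$. The horizontal gradient and divergence are $\nabla$ and $\dv$, and a \emph{unit vector} is always an element of $V_1$.

A \emph{word} is a product $X_1\cdots X_k$ with letters $X_i\in V_1$, and its \emph{length} is $\sum|X_i|$. By \cite[Lemma 1.40]{FoSt}, every $z\in\G$ is a word with at most $C$ letters and length at most $C\|z\|$.

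\subsection{Cones and splitting projections}\label{ss:cones}

For a unit vector $\nu$, the \emph{height} $h_\nu(x):=\langle\pi_1x,\nu\rangle$ is a $1$-Lipschitz homomorphism. Its level sets are the \emph{vertical hyperplanes}, and the sets $\{h_\nu>t\}$ with $t\in[-\infty,\infty]$ are the \emph{vertical half-spaces}. Let $W_\nu:=\ker h_\nu$. Every $x$ can be written uniquely as
\[
x=P_\nu(x)\cdot(h_\nu(x)\nu),\qquad P_\nu(x)\in W_\nu,
\]
and $\|P_\nu(x)\|\le2\|x\|$. In the coordinates $(w,t)\mapsto w\cdot t\nu$ the Haar measure is $dw\,dt$, where $dw=|\cdot|_\nu$ is a fixed multiple of the Lebesgue measure on $W_\nu$. We will use the following facts, see \cite[Lemma 2.20]{FS} and \cite[\S1.2]{Mer}:
\begin{equation}\label{eq:proj}
|P_\nu(xU)|_\nu=|P_\nu(U)|_\nu\le C\Ha^{Q-1}(U)\qquad\text{for all }x\in\G,\ U\subseteq\G.
\end{equation}

\begin{definition}
Let $C_\nu(\alpha):=\{z:|h_\nu(z)|\le\alpha\|P_\nu(z)\|\}$. A set $\Gamma$ is an \emph{intrinsic $\alpha$-Lipschitz graph} if for some $\nu$ we have $x^{-1}y\in C_\nu(\alpha)$ for all $x,y\in\Gamma$. It is \emph{entire} if moreover $P_\nu(\Gamma)=W_\nu$.
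\end{definition}

Every such graph is contained in an entire one, with a constant depending only on $\alpha$ and $\G$ \cite{FS}. It is therefore immaterial whether the graph in Theorem \ref{th:main} is required to be entire.

\subsection{Finite perimeter sets and Semmes surfaces}

A measurable set $E$ has \emph{finite perimeter} if there are a finite measure $\mu$ and a Borel field of unit vectors $\nu_E$ such that
\begin{equation}\label{eq:GG}
\int\langle\xi,\nu_E\rangle\,d\mu=-\int_E\dv\xi\qquad\text{for every compactly supported Lipschitz }\xi:\G\to V_1.
\end{equation}
We set $\Per(E):=\mu(\G)$. For the lower semicontinuity of the perimeter, the coarea formula, the compactness theorem and the isoperimetric inequality we refer to \cite{GN,FSSC}. The last of these implies that $E$ or its complement has finite measure.

A measurable set $F$ has \emph{constant normal} $\nu$ if, for each $X\in V_1$ with $\langle X,\nu\rangle\ge0$, we have $\chi_F(yX)\ge\chi_F(y)$ for almost every $y$. The words in such letters $X$ form a dilation invariant semigroup $\mathcal S_\nu$ with non-empty interior \cite[\S2]{BLD}.

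\begin{definition}\label{def:semmes}
A closed set $S\subseteq\G$ with more than one point is a \emph{Semmes surface} with constant $C_S$ if:
\begin{itemize}
\item[(i)] $\Ha^{Q-1}(S\cap B(x,r))\le C_Sr^{Q-1}$ for all $x\in\G$ and $r>0$,
\item[(ii)] for $x\in S$ and $0<r<\diam S$, the ball $B(x,r)$ contains two balls of radius $r/C_S$ that lie in different components of $\G\setminus S$.
\end{itemize}
With $\Pi$ ranging over the vertical hyperplanes, we let
\[
b\beta_S(x,r):=\inf_\Pi\frac1r\Big(\sup_{y\in S\cap B(x,r)}\dist(y,\Pi)+\sup_{y\in\Pi\cap B(x,r)}\dist(y,S)\Big).
\]
\end{definition}

\subsection{Free groups and boxes}\label{ss:free}

\begin{lemma}\label{l:lift}
It is enough to prove \eqref{eq:weak} when $\G$ is free and $|E|<\infty$.
\end{lemma}

\begin{proof}
Passing to the complement, we can assume $|E|<\infty$. Let $\mathbb F$ be the free group with the same first layer and step as $\G$, and let $\pi:\mathbb F\to\G$ be the quotient map. It sends each ball $\tilde B(x,r)$ of $\mathbb F$ onto $B(\pi x,r)$, and the vertical half-spaces of $\mathbb F$ are the preimages of those of $\G$. Let $Q'$ be the homogeneous dimension of $\ker\pi$. The fibres of $\pi$ meet $\tilde B(x,2r)$ in Haar measure at most $Cr^{Q'}$, and those over $B(\pi x,r)$ meet it in measure at least $cr^{Q'}$. For $\tilde E:=\pi^{-1}(E)$ this gives
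\[
a_E(\pi x,r)\le Ca_{\tilde E}(x,2r).
\]
Integration along the fibres commutes with horizontal derivatives, so $\tilde E$ has perimeter at most $C\varrho^{Q'}\Per(E)$ in $\tilde B(0,3\varrho)$. Apply the coarea formula to $\chi_{\tilde E}\min\{1,(3-\|\cdot\|/\varrho)_+\}$. We find a bounded set $E'$ that agrees with $\tilde E$ in $\tilde B(0,2\varrho)$ and satisfies
\[
\Per(E')\le C\varrho^{Q'}\big(\Per(E)+|E|/\varrho\big).
\]
Now write \eqref{eq:weak} for $E'$ with $\varepsilon/C$ in place of $\varepsilon$, keeping only $x\in\tilde B(0,\varrho)$ and radii below $\varrho$. Dividing by $\varrho^{Q'}$ and letting $\varrho\to\infty$ gives \eqref{eq:weak} for $E$.
\end{proof}

Suppose now that $\G$ is free. Every $A\in GL(V_1)$ extends to an automorphism of $\G$, still called $A$. It satisfies $\|Ax\|\le\|A\|\|x\|$, where $\|A\|$ is the operator norm on $V_1$. In particular orthogonal maps extend to isometries, so all unit vectors are equivalent. For $r,L>0$ define
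\[
A(\nu,r,L)\nu:=r\nu,\qquad A(\nu,r,L)Y:=LrY\quad\text{for }Y\in V_1,\ Y\perp\nu.
\]
This automorphism multiplies the Haar measure by $r^QL^q$, for an integer $q\ge1$ depending only on $\G$. We call \emph{boxes} the sets $x\cdot A(\nu,r,L)B(0,t)$. For $L\ge1$ we have $\|A(\nu,r,L)^{-1}\|=1/r$ and $\|A(\nu,r,L)-A(\nu',r,L)\|\le2Lr|\nu-\nu'|$. Hence for $L,L'\ge1$:
\begin{equation}\label{eq:frames}
\big\|A(\nu,r,L)^{-1}A(\nu',r,L')-A(\nu,1,L'/L)\big\|\le2L'|\nu-\nu'|.
\end{equation}
Each space $V_j\cap W_\nu$ is spanned by brackets in which at least one letter is orthogonal to $\nu$. It therefore splits into fixed subspaces on which $A(\nu,1,L)$ acts as $L^i$, with $i\ge1$. Since $\|x\|$ is comparable to $\max_j|x_j|^{1/j}$, where $x_j$ is the component of $x$ in $V_j$, we get
\begin{equation}\label{eq:shrink}
\|A(\nu,1,L)^{-1}w\|\le CL^{-1/s}\|w\|\qquad\text{for }w\in W_\nu,\ L\ge1.
\end{equation}
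This inequality is the origin of the exponent $2s$.

\begin{notation}\label{n:const}
By Baire's theorem and a dilation, there are $C_0\ge2$ and, for each unit vector $\nu$, a point $g_\nu$ with the following property. Every element of $B(g_\nu,1)$ is a word of length at most $C_0-1$ whose letters satisfy $\langle X,\nu\rangle\ge0$. By \eqref{eq:shrink} we can also fix $\Lambda\ge5C_0$ such that, for $L\ge1$:
\begin{equation}\label{eq:Lambda}
\|z\|\le2L^{1/s}r\ \text{ and }\ |h_\nu(z)|\le80C_0r\quad\Longrightarrow\quad\|A(\nu,r,L)^{-1}z\|\le\Lambda-5C_0.
\end{equation}
Finally, we fix a smooth probability density $\kappa$ supported in $B(0,1)$.
\end{notation}

\section{Finite perimeter sets are close to half-spaces at most scales}\label{s:gl}

In this section $\G$ is free, and $E$ is a fixed set of finite measure and finite perimeter. The proof of Theorem \ref{th:gl} has four parts. Subsection \ref{ss:defect} studies one box in which the normal is nearly constant, and Subsection \ref{ss:cal} shows that most boxes are of this kind. Subsection \ref{ss:chain} estimates the measure of the inverted boxes. Subsection \ref{ss:proof} finds an inverted box wherever $a_E$ is large, outside a small exceptional set.

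\subsection{Geometric implications of a nearly constant normal}\label{ss:defect}

For $x\in\G$ and $A\in GL(V_1)$ we let
\[
u_{x,A}(g):=\chi_E(x\cdot Ag),\qquad\av(x,A):=\int u_{x,A}\,\kappa.
\]

\begin{definition}
For $M\ge1$, let $\mathcal T_M$ be the set of non-negative $1$-Lipschitz functions supported in $B(0,M)$. The \emph{flux} and the \emph{defect} of a measurable $u:\G\to[0,1]$ are
\[
\Phi_u(\psi):=-\int u\nabla\psi\in V_1,\qquad\df_M(u,\nu):=\sup_{\psi\in\mathcal T_M}\dist\big(\Phi_u(\psi),[0,\infty)\nu\big).
\]
\end{definition}

For $\psi\in\mathcal T_M$ we have $\psi\le M$ and $|\Phi_u(\psi)|\le M^Q$. Also, $\df_M(1-u,-\nu)=\df_M(u,\nu)$.

Let $z=X_1\cdots X_k$ be a word of length at most $\ell$ and let $\psi\in C_c^\infty(\G)$. Put $z_{i,t}:=X_1\cdots X_{i-1}(tX_i)$ and $\psi_{i,t}(y):=\psi(yz_{i,t}^{-1})$. Since $\partial_t\psi_{i,t}=-X_i\psi_{i,t}$, we have
\begin{equation}\label{eq:transport}
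\int\big(u(yz)-u(y)\big)\psi(y)\,dy=\sum_i\int_0^1\langle\Phi_u(\psi_{i,t}),X_i\rangle\,dt.
\end{equation}
Each $\psi_{i,t}$ is supported within distance $\ell$ of the support of $\psi$. Its Lipschitz constant is at most $C(\ell)[\psi]$, where $[\psi]$ is the maximum of $\|Z\psi\|_\infty$ over $Z$ in a fixed basis of the whole of $\mathfrak g$.

The first lemma says that if the defect is small, a high density of $E$ can be carried upwards to a box of a different shape, and a low density downwards.

\begin{lemma}\label{l:move}
There is $C_1$, independent of $M$, with the following property. Let $A,A'\in GL(V_1)$, $x,p\in\G$, $0<t\le1$ and $\lambda\ge1$ satisfy
\[
\|(A')^{-1}A\|\le\lambda,\qquad p\cdot A'B(0,1)\subseteq x\cdot AB(0,M-C_0).
\]
Then for any unit vector $\nu$ there are $b_\pm\in B(0,1)$ such that the points $p_\pm:=p\cdot A'b_\pm\cdot(tA)g_{\pm\nu}$ satisfy
\[
\pm\big(\av(p_\pm,tA)-\av(p,A')\big)\ge-C_1\lambda^{Q+s}\,\df_M(u_{x,A},\nu).
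\]
\end{lemma}

\begin{proof}
Let $u:=u_{x,A}$, and let $\psi$ be the density of the image of $\kappa(b)\,db$ under $b\mapsto A^{-1}(x^{-1}p\cdot A'b)$. The automorphism $(A')^{-1}A$ has Jacobian at most $\lambda^Q$ and norm at most $C\lambda^s$ on $\mathfrak g$. Hence $[\psi]\le C\lambda^{Q+s}$.

For $g\in B(0,1)$, the point $z=\delta_t(g_\nu g)$ is a word of length at most $C_0$ whose letters satisfy $\langle X_i,\nu\rangle\ge0$. For such letters $\langle v,X_i\rangle\ge-|X_i|\dist(v,[0,\infty)\nu)$ for all $v\in V_1$. So the right-hand side of \eqref{eq:transport} is at least $-C_1\lambda^{Q+s}\df_M(u,\nu)$. Integrating against $\kappa(g)\,dg$ we get
\[
\int\av\big(p\cdot A'b\cdot(tA)g_\nu,\,tA\big)\kappa(b)\,db\ge\av(p,A')-C_1\lambda^{Q+s}\df_M(u,\nu),
\]
and this yields $b_+$. To find $b_-$, replace $(u,\nu)$ with $(1-u,-\nu)$.
\end{proof}

\begin{definition}[Inversions]
A function $u:\G\to[0,1]$ is \emph{$\nu$-inverted} if there are $p^\pm\in B(0,3\Lambda)$ such that
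\[
h_\nu(p^-)-h_\nu(p^+)\ge9,\qquad\int u(p^+g)\kappa(g)\,dg\ge\frac23,\qquad\int u(p^-g)\kappa(g)\,dg\le\frac13.
\]
It is \emph{strongly $\nu$-inverted} if this holds with $\Lambda$, $20C_0$, $\frac56$, $\frac16$ in place of $3\Lambda$, $9$, $\frac23$, $\frac13$.
\end{definition}

For a characteristic function, $\langle\Phi_u(\psi),\nu\rangle$ is the measure of the projection of the boundary on $W_\nu$, counted with sign and with weight $\psi$. The next proposition thus resembles the big projection theorem of \cite[\S2.3]{Mer}.

\begin{proposition}\label{p:flux}
There are $c_1>0$ and $M_0\ge3\Lambda+C_0$ such that, if $M\ge M_0$, $u$ is $\nu$-inverted and $\df_M(u,\nu)\le c_1$, then $\langle\Phi_u(\psi),\nu\rangle\ge c_1$ for some $\psi\in\mathcal T_M$.
\end{proposition}

\begin{proof}
Let $\psi^\pm(y):=\kappa((p^\pm)^{-1}y)$. Then
\[
\frac13\le\iint\big(u(yz)-u(y)\big)\psi^-(y)\psi^+(yz)\,dy\,dz,
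\]
and only the points $z\in B(0,6\Lambda+2)$ contribute. For one of them the integral in $y$ is at least $c$. Write this $z$ as a word of length at most $C$, and apply \eqref{eq:transport} to the function $y\mapsto\psi^-(y)\psi^+(yz)$. We obtain $\psi\in\mathcal T_{M_0}$ with $|\Phi_u(\psi)|\ge2c_1$, where $c_1$ and $M_0$ depend only on $\G$. The point of the ray $[0,\infty)\nu$ nearest to $\Phi_u(\psi)$ then has norm at least $c_1$, which is the claim.
\end{proof}

We now show that few short boxes inside a box of small defect can be inverted.

\begin{proposition}\label{p:count}
There is $C_2$ such that for every $K\ge1$ we can find $M\ge M_0$ and $\tau_*>0$ with the following property. Suppose $\df_M(u,\nu)\le\tau_*$ and let $D:=A(\nu,1,1/K)$. Let $\mathcal Y$ be the set of pairs $(y,A')\in B(0,4)\times GL(V_1)$ such that $\|A'-D\|\le\tau_*$ and $g\mapsto u(y\cdot A'g)$ is $\nu'$-inverted for some $\nu'$ with $|\nu'-\nu|\le\tau_*$. Then
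\[
\Big|\bigcup_{(y,A')\in\mathcal Y}y\cdot A'B(0,1)\Big|\le C_2K^{-5/2}.
\]
\end{proposition}

\begin{proof}
We take $\tau_*\le1/K$, so that $\|D^{-1}A'\|\le2$. Among the points $y$ occurring in $\mathcal Y$, choose a maximal family $y_1,\dots,y_n$ with $\|D^{-1}(y_i^{-1}y_j)\|\ge3$ for $i\ne j$. The boxes $y_i\cdot DB(0,5)$ cover the union in the statement, so its measure is at most $5^QnK^{-q}$. It is therefore enough to show that $n\le C'K^{q-5/2}$, where $C'$ is the constant of Theorem \ref{t:cn} for $\Lambda'=3\Lambda+2$.

Suppose this fails along a sequence of examples with $M\to\infty$ and $\tau_*\to0$. In each example keep exactly $n:=\lfloor C'K^{q-5/2}\rfloor+1$ points. Along a subsequence the functions converge weakly$^*$ in $L^\infty$, and the normals, the points $y_i$ and the points $p_i^\pm$ converge. We use the same letters for the limits.

In the limit $\df_M(u,\nu)=0$ for all $M$. By \eqref{eq:transport}, $u(yX)\ge u(y)$ almost everywhere whenever $\langle X,\nu\rangle\ge0$. Hence $F:=\{u>1/2\}$ has constant normal $\nu$. The averages in the definition of inversion pass to the limit, because the corresponding densities converge in $L^1$. So each function $g\mapsto u(y_i\cdot Dg)$ is $\nu$-inverted.

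It follows that $F$ has positive measure in $y_i\cdot DB(p_i^+,1)$, and its complement has positive measure in $y_i\cdot DB(p_i^-,1)$. The heights on the second box exceed those on the first by at least $7$. Therefore the disjoint boxes $y_i\cdot DB(0,1)$ all lie in the set estimated in Theorem \ref{t:cn}, with $\lambda=1/K$. This gives $nK^{-q}\le C'K^{-5/2}$, a contradiction.
\end{proof}

\begin{notation}\label{n:K}
Let $\theta:=2^{-(Q+s+1)}$. Fix a power of two $K\ge\theta^{-2}$ such that $C_2K^{-1/2}\le\theta^2/2$, and let $M,\tau_*$ be given by Proposition \ref{p:count}. These numbers depend only on $\G$. From now on we write $\mathcal T$ and $\df$ for $\mathcal T_M$ and $\df_M$.
\end{notation}

\subsection{Construction of the calibrations}\label{ss:cal}

In this subsection we attach to $E$ a reference normal at each scale, and we estimate how often the true normal departs from it. For $R>0$ let
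\[
I(R):=\max\Big\{\int\langle\xi,\nu_E\rangle\,d\mu:\ \xi:\G\to V_1,\ |\xi|\le1,\ \mathrm{Lip}(\xi)\le1/R\Big\}.
\]
The maximum exists by the Arzel\`a--Ascoli theorem, and we fix a maximiser $\xi_R$. The function $I$ is non-increasing and takes values in $[0,\Per(E)]$. Hence the gaps $\Delta(r,R):=I(r/4)-I(R)$ telescope: for integers $i,j\ge0$,
\begin{equation}\label{eq:tele}
\sum_{\rho\in2^{\mathbb Z}}\Delta(2^{-i}\rho,2^j\rho)\le(i+j+2)\Per(E).
\end{equation}

\begin{definition}
Let $A=A(\nu,r,L)$ with $L\ge1$, and let $x\in\G$. For $\psi\in\mathcal T$ define $\tilde\psi(x\cdot Ag):=\psi(g)$. The \emph{excess} is
\[
\ex(x,A;R):=\frac{1}{r^{Q-1}L^q}\sup_{\psi\in\mathcal T}\Big(\Big|\int\tilde\psi\,\nu_E\,d\mu\Big|-\int\tilde\psi\,\langle\xi_R,\nu_E\rangle\,d\mu\Big).
\]
\end{definition}

The function $\tilde\psi$ is $(1/r)$-Lipschitz, and it is supported in $x\cdot AB(0,M)\subseteq B(x,MLr)$.

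\begin{proposition}\label{p:pack}
Let $r\le R$, $L\ge1$ and $e>0$. Let $\mathcal F$ be a set of pairs $(x,\nu)$ that is \emph{coherent}, in the sense that
\[
|\nu-\nu'|\le1/L\qquad\text{whenever }(x,\nu),(x',\nu')\in\mathcal F\text{ and }d(x,x')\le2MLr.
\]
If $\ex(x,A(\nu,r,L);R)>e$ for all $(x,\nu)\in\mathcal F$, then
\[
\Big|\bigcup_{(x,\nu)\in\mathcal F}x\cdot A(\nu,r,L)B(0,M)\Big|\le Ce^{-1}r\,\Delta(r,R).
\]
\end{proposition}

\begin{proof}
Take $n$ pairwise disjoint boxes of the family. For each of them choose a function $\tilde\psi_i$ showing that the excess is larger than $e$, and a unit vector $X_i$ in the direction of $\int\tilde\psi_i\nu_E\,d\mu$. The field
\[
\xi:=\Big(1-\sum_i\frac{\tilde\psi_i}M\Big)\xi_R+\sum_i\frac{\tilde\psi_i}MX_i
\]
satisfies $|\xi|\le1$ by convexity, and $\mathrm{Lip}(\xi)\le1/R+2/r\le4/r$. Therefore
\[
I(r/4)\ge\int\langle\xi,\nu_E\rangle\,d\mu\ge I(R)+nM^{-1}e\,r^{Q-1}L^q.
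\]
This bounds $n$, so there is a finite maximal disjoint subfamily. Any box $x'\cdot A'B(0,M)$ of the family meets a selected box $x\cdot AB(0,M)$. Then $d(x,x')\le2MLr$, and $\|A^{-1}A'\|\le3$ by \eqref{eq:frames}. Hence $x'\cdot A'B(0,M)\subseteq x\cdot AB(0,7M)$. The union thus has measure at most $n(7M)^Qr^QL^q$.
\end{proof}

A small excess implies a small defect. If the box is also inverted, the big projection forces its normal to agree with the calibration.

\begin{proposition}\label{p:align}
There is $C_3\ge1$ with the following property. Let $A=A(\nu,r,L)$ with $L\ge1$, let $u:=u_{x,A}$, and let $\zeta\in V_1$ satisfy $|\zeta|\le1$. Put
\[
e:=\ex(x,A;R)+Lr/R+|\zeta-\xi_R(x)|.
\]
\begin{itemize}
\item[(i)] If $\zeta\in[0,\infty)\nu$ or $|\zeta|\le1/2$, then $\df(u,\nu)\le C_3L\sqrt e$.
\item[(ii)] If $u$ is $\nu$-inverted and $\df(u,\nu)\le c_1$, then $|\zeta-\nu|\le C_3\big(\df(u,\nu)/L+\sqrt e\big)$.
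\end{itemize}
\end{proposition}

\begin{proof}
Let $\psi\in\mathcal T$. A change of variables gives
\[
v:=A(\nu,1,L)^{-1}\Phi_u(\psi)=\frac1{r^{Q-1}L^q}\int\tilde\psi\,\nu_E\,d\mu,\qquad|v|\le M^Q.
\]
The divergence of $\tilde\psi\,(\xi_R-\xi_R(x))$ is bounded by $CL/R$ and is supported in a set of measure $Cr^QL^q$. By \eqref{eq:GG},
\[
\Big|\int\tilde\psi\,\langle\xi_R-\xi_R(x),\nu_E\rangle\,d\mu\Big|\le Cr^{Q-1}L^q\cdot\frac{Lr}R.
\]
Hence $|v|-\langle v,\zeta\rangle\le Ce$. Since $|\zeta|\le1$, it follows that
\begin{equation}\label{eq:v}
\big|v-|v|\zeta\big|^2\le2|v|\big(|v|-\langle v,\zeta\rangle\big)\le Ce.
\end{equation}
In both cases of (i), this gives $\dist(v,[0,\infty)\nu)\le C\sqrt e$. The map $A(\nu,1,L)$ preserves the ray and has norm $L$, so (i) follows.

For (ii), choose $\psi$ as in Proposition \ref{p:flux}. Then $\Phi_u(\psi)=t\nu+Y$ with $t\ge c_1$, $Y\perp\nu$ and $|Y|\le\df(u,\nu)$. So $v=t\nu+Y/L$, and $v/|v|$ is within $C\df(u,\nu)/L$ of $\nu$. By \eqref{eq:v} it is also within $C\sqrt e$ of $\zeta$.
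\end{proof}

\subsection{Inverted boxes are rare}\label{ss:chain}

This subsection is the core of the proof. We lengthen an inverted box until the excess becomes large, and then we count how many inverted boxes can stop in the same place.

\begin{proposition}\label{p:chain}
There are $0<\tau_0\le c_1$ and $C_4$ with the following property. Let $r>0$, $L\ge1$ and $R\ge C_4L^3r$. Let $Y(r,L,R)$ be the set of those $x$ for which there is a unit vector $\nu$ such that $u:=u_{x,A(\nu,r,L)}$ is strongly $\nu$-inverted and
\[
\df(u,\nu)\le\tau_0,\qquad|\nu-\xi_R(x)|\le\frac1{4L}.
\]
Then
\[
|Y(r,L,R)|\le CrL^2\sum_{k\ge1}2^{-k}\Delta(r,K^{4k}R).
\]
\end{proposition}

\begin{proof}
The number $\tau_0$ will be subject to finitely many smallness conditions, which depend only on $\G$. Let $C_4:=(2C_3/\tau_0)^2$ and
\[
L_k:=K^kL,\qquad R_k:=K^{4k}R,\qquad\tau_k:=\theta^k\tau_0,\qquad e_k:=\Big(\frac{\tau_k}{2C_3L_k}\Big)^2.
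\]
Since $K\ge\theta^{-2}$, we have $L_kr/R_k\le e_k$. For $x\in Y:=Y(r,L,R)$, let $n_0(x)$ be a vector $\nu$ as in the statement. For $k\ge1$ let $n_k(x):=\xi_{R_k}(x)/|\xi_{R_k}(x)|$, whenever this is defined. Put $A_k=A_k(x):=A(n_k(x),r,L_k)$ and $u_k:=u_{x,A_k}$. We say that $x$ \emph{survives step} $k\ge1$ if it survives the previous steps and
\[
\text{(a)}\quad\ex(x,A_{k-1};R_k)\le e_k,\qquad\qquad\text{(b)}\quad\ex(x,A_k;R_k)\le e_k.
\]
We claim that for $k=0$, and for every $k\ge1$ such that $x$ survives step $k$:
\begin{equation}\label{eq:ind}
\df(u_k,n_k)\le\tau_k\qquad\text{and}\qquad u_k\text{ is }n_k\text{-inverted}.
\end{equation}
This holds for $k=0$ by the definition of $Y$. Suppose it holds for all indices smaller than $k$.

\medskip\noindent\emph{The normals stay aligned.}
Assume (a). Proposition \ref{p:align}(ii), applied to $A_{k-1}$ with $\zeta=\xi_{R_k}(x)$, gives
\[
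|\xi_{R_k}(x)-n_{k-1}|\le C_3\big(\tau_{k-1}/L_{k-1}+\sqrt{2e_k}\big)\le2C_3\tau_0/L_{k-1}\le1/2.
\]
So $|\xi_{R_k}(x)|\ge1/2$, the vector $n_k$ is defined, and (b) makes sense. Moreover
\begin{equation}\label{eq:normals}
|n_k-n_{k-1}|\le4C_3\tau_0/L_{k-1},\qquad\text{and hence}\qquad|n_l-n_j|\le8C_3\tau_0/L_j\quad\text{for }j\le l\le k.
\end{equation}
For $\tau_0$ small, \eqref{eq:frames} then yields
\begin{equation}\label{eq:nested}
\|A_l^{-1}A_j\|\le2\quad\text{for }j\le l\le k,\qquad\qquad\|A_{j-1}^{-1}A_j\|\le2K\quad\text{for }1\le j\le k.
\end{equation}
If (b) holds as well, Proposition \ref{p:align}(i) gives $\df(u_k,n_k)\le C_3L_k\sqrt{2e_k}\le\tau_k$.

\medskip\noindent\emph{The inversion persists.}
Let $p^\pm\in B(0,\Lambda)$ be the points of the strong inversion of $u_0$, and let $p_0^\pm:=x\cdot A_0p^\pm$. Put $t_j:=2^{-j}$ for $0\le j<k$, and $t_k:=1$. For $j=1,\dots,k$ we obtain $p_j^\pm$ from $p_{j-1}^\pm$ by Lemma \ref{l:move}, used with the sign $\pm$ and with
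\[
A'=t_{j-1}A_{j-1},\qquad A=A_j,\qquad t=t_j,\qquad\nu=n_j,\qquad\lambda=2^jK.
\]
Let us check the inclusion required by the lemma. A point of $p_{j-1}^\pm\cdot A'B(0,1)$ is obtained from $p_0^\pm$ by right multiplication by factors $(t_iA_i)g_{\pm n_i}$ and $(t_iA_i)b_i$, where $i<j$ and $b_i\in B(0,1)$. By \eqref{eq:nested} it lies in
\[
p_0^\pm\cdot A_jB\Big(0,2C_0\sum_{i<j}t_i\Big)\subseteq p_0^\pm\cdot A_jB(0,4C_0)\subseteq x\cdot A_jB(0,3\Lambda),
\]
and $3\Lambda\le M-C_0$. The total loss in the averages is at most
\[
\sum_{j\ge1}C_1(2^jK)^{Q+s}\theta^j\tau_0=C_1K^{Q+s}\tau_0\le1/6.
\]
So $\av(p_k^+,A_k)\ge2/3$ and $\av(p_k^-,A_k)\le1/3$.

The points $q^\pm:=A_k^{-1}(x^{-1}p_k^\pm)$ are within $5C_0$ of $A_k^{-1}A_0p^\pm$, so they belong to $B(0,3\Lambda)$. Finally, $h_{n_k}(A_k^{-1}A_0p^\pm)=\langle n_k,A_0\pi_1p^\pm\rangle/r$ differs from $h_{n_0}(p^\pm)$ by at most $\Lambda L|n_k-n_0|\le1/2$. Hence
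\[
h_{n_k}(q^-)-h_{n_k}(q^+)\ge20C_0-1-10C_0\ge9.
\]
This proves \eqref{eq:ind}.

\medskip\noindent\emph{The points that stop at step $k$.}
If $u_k$ is inverted then $|E|\ge cr^QL_k^q$. Since $|E|<\infty$, no point survives all steps. So $Y=\bigcup_{k\ge1}Y_k$, where $Y_k$ is the set of points that first fail at step $k$. Fix $k$ and let
\[
U_j:=\Big|\bigcup_{x\in Y_k}x\cdot A_j(x)B(0,1)\Big|,\qquad0\le j\le k-1.
\]
For $j\ge1$, and for points at which $|\xi_{R_j}|\ge1/2$, we have
\begin{equation}\label{eq:coh}
d(x,y)\le2ML_jr\quad\Longrightarrow\quad|n_j(x)-n_j(y)|\le4d(x,y)/R_j\le8Me_j\le\tau_0/L_j.
\end{equation}
So the pairs $(x,n_j(x))$ are coherent for the parameters $r,L_j$. For $j=0$ this follows from $|n_0-\xi_R|\le1/(4L)$. We apply Proposition \ref{p:pack} separately to the points of $Y_k$ that fail (a), and to those that satisfy (a) and fail (b). For the latter, $A_{k-1}B(0,1)\subseteq A_kB(0,2)$ by \eqref{eq:nested}. We obtain
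\begin{equation}\label{eq:top}
U_{k-1}\le Ce_k^{-1}r\,\Delta(r,R_k)\le C\theta^{-2k}K^{2k}L^2r\,\Delta(r,R_k).
\end{equation}

We now show that $U_{j-1}\le C_2K^{-5/2}U_j$ for $1\le j\le k-1$. Choose a maximal disjoint family of boxes $B_i:=x_i\cdot A_j(x_i)B(0,1)$ with $x_i\in Y_k$. For each $y\in Y_k$, the box $y\cdot A_j(y)B(0,1)$ meets some $B_i$. By \eqref{eq:coh} and \eqref{eq:frames} we then have $y\in x_i\cdot A_j(x_i)B(0,4)$. By \eqref{eq:normals} and \eqref{eq:coh}, the vector $\nu:=n_j(x_i)$ satisfies $|n_{j-1}(y)-\nu|\le5C_3\tau_0/L_{j-1}$. Therefore
\[
\big\|A_j(x_i)^{-1}A_{j-1}(y)-A(\nu,1,1/K)\big\|\le10C_3\tau_0\le\tau_*.
\]
In view of \eqref{eq:ind}, we can apply Proposition \ref{p:count} to $u_{x_i,A_j(x_i)}$. It shows that the boxes $y\cdot A_{j-1}(y)B(0,1)$ associated with $B_i$ cover a set of measure at most $C_2K^{-5/2}|B_i|$. Summing over $i$ gives the inequality.

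Together with \eqref{eq:top} and the choice of $K$ in Notation \ref{n:K}, this yields
\[
|Y_k|\le U_0\le C\big(C_2K^{-1/2}\theta^{-2}\big)^kL^2r\,\Delta(r,R_k)\le C2^{-k}L^2r\,\Delta(r,R_k).\qedhere
\]
\end{proof}

\subsection{Proof of the Carleson estimate}\label{ss:proof}

It remains to pass from boxes to balls. We show that, outside a small set, no point of $E$ lies much lower than a nearby point of its complement.

\begin{proposition}\label{p:order}
Let $N\ge1$ be an integer. For each $\rho\in2^{\mathbb Z}$ there is a Borel set $Z_\rho$ such that:
\begin{itemize}
\item[(i)] $\sum_{\rho}\rho^{-1}|Z_\rho|\le C2^{(2s-1)N}N^{2Q+2s+3}\Per(E)$,
\item[(ii)] for every $x\in\G$ there is a unit vector $\nu$ such that $h_\nu(p^-)-h_\nu(p^+)<40C_02^{-N}\rho$, whenever $p^+,p^-\in B(x,\rho)\setminus Z_\rho$ are density points of $E$ and of $\G\setminus E$ respectively.
\end{itemize}
\end{proposition}

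\begin{proof}
Choose first a small $\eta>0$ and then a large integer $N_0$, both depending only on $\G$. Put
\[
R:=2^{4sN+N_0}\rho,\qquad r_i:=2^{-i}\rho,\qquad\omega_i:=\eta(1+i)^{-2},\qquad\omega:=\eta(sN)^{-(Q+s+1)}.
\]
Let $n(x):=\xi_R(x)/|\xi_R(x)|$ if $|\xi_R(x)|\ge1/2$, and let $n(x)$ be one fixed unit vector otherwise. We define three sets.
\begin{itemize}
\item $Z^1$ is the set of $p$ such that $\ex(p,r_i\mathrm{Id};R)>\omega_i^2$ for some $i\ge0$.
\item $Z^2$ is the set of $p$ such that $\ex(p,A(n(x),r_i,2^j);R)>4^{-j}\omega^2$ for some $x\in B(p,\rho)$, $1\le i\le N$ and $1\le j\le si$.
\item $Z^3$ is the union of the sets $Y(r_i,2^{si},R)$ for $1\le i\le N$.
\end{itemize}
Let $Z_\rho$ be a Borel set containing $Z^1\cup Z^2\cup Z^3$ and having the same measure.

We estimate $Z^1$ and $Z^2$ with Proposition \ref{p:pack}. In $Z^1$ the boxes are balls, so coherence holds with any fixed normal. In $Z^2$ the pairs $(p,n(x))$ form two coherent families, according to whether $|\xi_R(x)|\ge1/2$ or not. This is because $4(2M2^jr_i+2\rho)/R\le2^{-j}$. We estimate $Z^3$ with Proposition \ref{p:chain}, which applies if $2^{N_0}\ge C_4$. Using \eqref{eq:tele}, we bound $\sum_\rho\rho^{-1}|Z_\rho|$ by $C\Per(E)$ times
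\[
\sum_{i\ge0}2^{-i}\omega_i^{-2}(i+N)+\sum_{i=1}^N\sum_{j=1}^{si}2^{-i}4^j\omega^{-2}N+\sum_{i=1}^N2^{-i}4^{si}\sum_{k\ge1}2^{-k}(k+N).
\]
This proves (i).

For $N_0$ large we have $r_i/R\le\omega_i^2$ for all $i\ge0$, and $(2^jr_i+\rho)/R\le4^{-j}\omega^2$ for $j\le sN$. Let $p\in B(x,\rho)\setminus Z_\rho$. Proposition \ref{p:align}(i), applied with $\zeta=\xi_R(p)$ and with $\zeta=\xi_R(x)$, gives
\begin{equation}\label{eq:good}
\df\big(u_{p,r_i\mathrm{Id}},n(p)\big)\le2C_3\omega_i,\qquad\df\big(u_{p,A(n(x),r_i,2^j)},n(x)\big)\le2C_3\omega,
\end{equation}
for the indices occurring in $Z^1$ and in $Z^2$ respectively.

We prove (ii) with $\nu:=n(x)$. If it fails, there is $1\le i\le N$ such that
\[
40C_0r_i\le h_\nu(p^-)-h_\nu(p^+)<80C_0r_i.
\]
Let $L:=2^{si}$ and $A_*:=A(\nu,r_i,L)$. Since $p^+$ is a density point, $\av(p^+,r_{i_0}\mathrm{Id})\ge11/12$ for some $i_0>i$. Starting from this average we apply Lemma \ref{l:move} repeatedly, with the sign $+$ and with $p^+$ as the centre $x$ of the lemma. At each application, $A'$ is the map $tA$ of the previous one.
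\begin{itemize}
\item First we take $A=r_l\mathrm{Id}$ for $l=i_0-1,\dots,i$, with $t=1$, $\lambda=2$ and normal $n(p^+)$.
\item Then we take $A=A(\nu,r_i,2^j)$ for $j=1,\dots,si$, with $\lambda=2sN$ and normal $\nu$. Here $t=1/(sN)$, except that $t=1$ for $j=si$.
\end{itemize}
Measure displacements by $\|A^{-1}\cdot\|$, where $A$ is the current map. The first phase contributes at most $2C_0$, since the radii are geometric. The steps with $t=1/(sN)$ contribute at most $C_0$ in total, and so does the last step. In particular the inclusion required by the lemma always holds. By \eqref{eq:good}, the total loss in the averages is at most
\[
C\sum_l\omega_l+C\,sN\,(2sN)^{Q+s}\omega\le C\eta\le1/12.
\]
We argue in the same way from $p^-$, with the sign $-$. We obtain points $q^\pm\in p^\pm\cdot A_*B(0,4C_0)$ such that $\av(q^+,A_*)\ge5/6$ and $\av(q^-,A_*)\le1/6$.

Since $d(p^+,p^-)\le2\rho=2L^{1/s}r_i$, \eqref{eq:Lambda} shows that $q^\pm\in p^+\cdot A_*B(0,\Lambda)$. Also $h_\nu(q^-)-h_\nu(q^+)\ge32C_0r_i$. So $u_{p^+,A_*}$ is strongly $\nu$-inverted. By \eqref{eq:good} its defect is at most $2C_3\omega\le\tau_0$. Proposition \ref{p:align}(ii) now gives $|\xi_R(p^+)-\nu|\le C\omega/L\le1/(4L)$. Thus $p^+\in Z^3$, a contradiction.
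\end{proof}

\begin{proof}[Proof of Theorem \ref{th:gl}]
By Lemma \ref{l:lift} we can work in the setting of this section. Given $x$ and $\rho$, take $\nu$ as in Proposition \ref{p:order}(ii). Let $t\le+\infty$ be the infimum of $h_\nu$ over the density points of $E$ in $B(x,\rho)\setminus Z_\rho$. Inside $B(x,\rho)$ and up to a null set, $E\triangle\{h_\nu>t\}$ is contained in $Z_\rho\cup\{t\le h_\nu\le t+40C_02^{-N}\rho\}$. Hence
\[
a_E(x,\rho)\le\rho^{-Q}|Z_\rho\cap B(x,\rho)|+C2^{-N}.
\]
The integral in $x$ of the first term on the right is $|Z_\rho|$. By Chebyshev's inequality and Proposition \ref{p:order}(i),
\[
\sum_{\rho\in2^{\mathbb Z}}\rho^{-1}\big|\{x:a_E(x,\rho)>(C+1)2^{-N}\}\big|\le C2^{2sN}N^{2Q+2s+3}\Per(E).
\]
Since $a_E(x,r)\le2^Qa_E(x,\rho)$ for $\rho/2\le r\le\rho$, choosing $2^{-N}$ comparable to $\varepsilon$ proves \eqref{eq:weak}. Finally $a_E\le1$, so \eqref{eq:strong} follows by integrating \eqref{eq:weak} against $p\varepsilon^{p-1}d\varepsilon$.
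\end{proof}

\section{Semmes surfaces have big pieces of intrinsic Lipschitz graphs}\label{s:semmes}

In this section $\G$ is any Carnot group, $S$ is a Semmes surface, and $\sigma:=\Ha^{Q-1}\llcorner S$. Constants may also depend on $C_S$. We show that $S$ has big projections, then that it is flat at most scales, and finally we construct the graph.

\subsection{Separation implies big projections}

\begin{proposition}\label{p:bp}
For any $x\in S$ and $0<r<\diam S$ there is a unit vector $\nu$ such that $|P_\nu(S\cap B(x,r))|_\nu\ge cr^{Q-1}$. In particular $\sigma(B(x,r))\ge cr^{Q-1}$.
\end{proposition}

\begin{proof}
Let $C'$ be a large constant, and let $B_1,B_2\subseteq B(x,r/C')$ be the two balls given by Definition \ref{def:semmes}. Since $\int|B_1\cap B_2z^{-1}|\,dz=|B_1||B_2|$, there is $z\in B(0,2r/C')$ such that $U:=B_1\cap B_2z^{-1}$ has measure at least $cr^Q$. Write $z=X_1\cdots X_k$ with $k\le C$ and length at most $C\|z\|\le r/2$.

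For $y\in U$, the broken line through $y,\,yX_1,\dots,\,yz$ joins $B_1$ to $B_2$ inside $B(x,r)$. So it meets $S$. Hence there is an index $i$ such that the $i$-th segment meets $S$ for a set of $y$ of measure at least $cr^Q$. Let $\nu:=X_i/|X_i|$. The initial points $yX_1\cdots X_{i-1}$ of these segments form a set of the same measure. They lie in $B(x,r)$ and project into $P_\nu(S\cap B(x,r))$. Therefore
\[
cr^Q\le2r\,|P_\nu(S\cap B(x,r))|_\nu.
\]
The last assertion follows from \eqref{eq:proj}.
\end{proof}

\subsection{Semmes surfaces are flat at most scales}

The complement of $S$ may have many components. We will apply Theorem \ref{th:gl} to a random union of them, by means of the following lemma.

\begin{lemma}\label{l:four}
For every $0<\varepsilon<1$ there is $\vartheta>0$ with the following property. Let $x\in S$ and $0<r<\diam S$. Let $\Omega_1,\Omega_2$ be the components of $\G\setminus S$ containing the two balls of Definition \ref{def:semmes}, and let $U$ be a union of other components. If each of the sets
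\[
U,\qquad U\cup\Omega_1,\qquad U\cup\Omega_2,\qquad U\cup\Omega_1\cup\Omega_2
\]
satisfies $a_{(\cdot)}(x,4r)\le\vartheta$, then $b\beta_S(x,r)\le\varepsilon$.
\end{lemma}

\begin{proof}
We can assume $x=0$ and $r=1$. We first show that, given $\eta>0$, for $\vartheta$ small there is a vertical half-space $H$ with
\begin{equation}\label{eq:two}
|(\Omega_1\triangle H)\cap B(0,4)|+|(\Omega_2\triangle(\G\setminus H))\cap B(0,4)|\le\eta.
\end{equation}
Otherwise there is a sequence of counterexamples with $\vartheta\to0$. Along a subsequence, the four sets converge in $L^1(B(0,4))$ to half-spaces $H_0,H_1,H_2,H_3$. In the ball we have
\[
\chi_{H_1}+\chi_{H_2}=\chi_{H_0}+\chi_{H_3},\qquad H_0\subseteq H_1\cap H_2.
\]
The limits $H_1\setminus H_0$ and $H_2\setminus H_0$ of $\Omega_1$ and $\Omega_2$ are disjoint and have positive measure. So $H_1\ne H_2$, and both $\partial H_1$ and $\partial H_2$ cut the interior of the ball. If these two hyperplanes were different, differentiating the identity would show that $H_0$ equals $H_1$ or $H_2$, which is false. Hence $H_1$ and $H_2$ are complementary and $H_0$ is null in the ball. Then \eqref{eq:two} holds far along the sequence with $H=H_1$, a contradiction.

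Take $\eta$ much smaller than $(\varepsilon/2C_S)^Q$, and let $\Pi:=\partial H$. Suppose some $y\in S\cap B(0,1)$ has $\dist(y,\Pi)>\varepsilon/2$. Then $B(y,\varepsilon/2)$ lies on one side of $\Pi$, say in $H$. It contains two balls of radius $\varepsilon/2C_S$ in different components, and one of them misses $\Omega_1$. This contradicts \eqref{eq:two}.

Suppose now some $y\in\Pi\cap B(0,1)$ has $\dist(y,S)>\varepsilon/2$. The ball $B(y,\varepsilon/2)$ is connected, so it misses $\Omega_1$ or $\Omega_2$. But it has measure at least $(\varepsilon/4)^Q$ on each side of $\Pi$, and this again contradicts \eqref{eq:two}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}(ii)]
We can assume $\varepsilon<1$. Select each component of $\G\setminus S$ independently with probability $1/2$. Let $E$ be the union of the selected components, intersected with the open ball of centre $x_0$ and radius $7R$.

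By Proposition \ref{p:bp} and Definition \ref{def:semmes}(i), for small $t$ the set $S\cap B(x_0,8R)$ can be covered by $C(R/t)^{Q-1}$ balls of radius $t$. So the $t$-neighbourhood of $\partial E$ has measure at most $CtR^{Q-1}$. Approximating $\chi_E$ by $\min\{1,\dist(\cdot,\G\setminus E)/t\}$, we find $\Per(E)\le CR^{Q-1}$.

Let $x\in S\cap B(x_0,R)$ and $r<R$. If $a_E(x,4r)>\vartheta$, then $a_E(y,5r)>(4/5)^Q\vartheta$ for all $y\in B(x,r)$. Fubini's theorem and Definition \ref{def:semmes}(i) give
\[
\sigma\big(\{x\in B(x_0,R):a_E(x,4r)>\vartheta\}\big)\le Cr^{-1}\big|\{y:a_E(y,5r)>(4/5)^Q\vartheta\}\big|.
\]
By Theorem \ref{th:gl}, the integral of the left-hand side against $dr/r$ over $(0,R)$ is at most $C(\vartheta)R^{Q-1}$, whichever components were selected. On the other hand, if $b\beta_S(x,r)>\varepsilon$, then Lemma \ref{l:four} shows that $a_E(x,4r)>\vartheta$ with probability at least $1/4$. Taking expectations completes the proof.
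\end{proof}

\subsection{Construction of the intrinsic Lipschitz graph}

Flatness together with a big projection gives a cone condition. The following lemma is the form we need of the cone proposition in \cite[\S2.2]{Mer}; see also \cite[Lemma 2.19]{DS2} and \cite[Lemma 3.8]{CFO}.

\begin{lemma}\label{l:cone}
For every $0<\eta<1$ there are $\varepsilon,\alpha>0$ with the following property. Suppose $x\in S$, $b\beta_S(x,r)\le\varepsilon$ and $|P_\nu(S\cap B(x,r))|_\nu\ge\eta r^{Q-1}$. Then $x^{-1}y$ and $y^{-1}x$ belong to $C_\nu(\alpha)$ for every $y\in S$ with $r/4\le d(x,y)\le r$.
\end{lemma}

\begin{proof}
By \eqref{eq:proj} we can assume $x=0$ and $r=1$. There is a unit vector $\mathfrak n$ such that $|h_{\mathfrak n}|\le4\varepsilon$ on $S\cap B(0,1)$. Let $\gamma:=|\langle\mathfrak n,\nu\rangle|$. From the identity
\begin{equation}\label{eq:heights}
h_{\mathfrak n}(z)=h_{\mathfrak n}(P_\nu z)+h_\nu(z)\langle\mathfrak n,\nu\rangle
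\end{equation}
we see that $P_\nu(S\cap B(0,1))$ lies in the strip $W_\nu\cap B(0,2)\cap\{|h_{\mathfrak n}|\le4\varepsilon+\gamma\}$. If $\gamma\le1/2$, this strip has measure at most $C(\varepsilon+\gamma)$. So for $\varepsilon$ small we have in any case $\gamma\ge\gamma_0:=c\eta$.

Let $\alpha:=2/\gamma_0$, and let $z$ be $y$ or $y^{-1}$. If $z\notin C_\nu(\alpha)$, then $\|P_\nu z\|\le\gamma_0|h_\nu(z)|/2$, and so $|h_\nu(z)|\ge\|z\|/2\ge1/8$. Now \eqref{eq:heights} gives $4\varepsilon\ge|h_{\mathfrak n}(z)|\ge\gamma_0/16$, which is false for $\varepsilon$ small.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}(i)]
Let $S_0:=S\cap B(x_0,R)$. By Proposition \ref{p:bp} there is $\nu$ such that $|P_\nu(S_0)|_\nu\ge c_2R^{Q-1}$. Let $r_j:=2^{3-j}R$ for $j\ge0$.

Let $G_1$ be the Borel set of those $x\in S_0$ for which $|P_\nu(S\cap B(x,r_j))|_\nu<\eta r_j^{Q-1}$ for some $j\ge5$. By Vitali's lemma, $G_1$ is covered by such balls $B(x_i,\varrho_i)$ with the $B(x_i,\varrho_i/5)$ pairwise disjoint. Proposition \ref{p:bp} gives
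\[
|P_\nu(G_1)|_\nu\le\eta\sum_i\varrho_i^{Q-1}\le C\eta\,\sigma(B(x_0,2R))\le c_2R^{Q-1}/4,
\]
provided $\eta$ is small. Fix such an $\eta$, and take $\varepsilon$ and $\alpha$ from Lemma \ref{l:cone}.

We say that $j$ is \emph{bad} for $x$ if $j\le4$ or $b\beta_S(x,r_j)>\varepsilon$. In the second case $b\beta_S(x,r)>\varepsilon/2$ for $r_j\le r\le2r_j$. By Theorem \ref{th:main}(ii), the integral over $S_0$ of the number of bad indices is at most $CR^{Q-1}$. Let $G_2$ be the set of points of $S_0$ with more than $N$ bad indices. For a large constant $N$, \eqref{eq:proj} gives $|P_\nu(G_2)|_\nu\le c_2R^{Q-1}/4$. Using \eqref{eq:proj} once more, we see that $S':=S_0\setminus(G_1\cup G_2)$ satisfies $\sigma(S')\ge cR^{Q-1}$.

There are an integer $m$, depending only on $\G$, and Borel maps $f_j:\G\to\{1,\dots,m\}$ such that
\[
r_j/4\le d(x,y)<r_j/2\quad\Longrightarrow\quad f_j(x)\ne f_j(y).
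\]
Indeed, colour a maximal $(r_j/10)$-separated set so that distinct points within distance $r_j$ have different colours, and give each point of $\G$ the colour of a nearest point of this set. Choose $\gamma_j\in\{1,\dots,m\}$ independently and uniformly at random, and let
\[
\Gamma:=\{x\in S':f_j(x)=\gamma_j\text{ for every }j\text{ that is bad for }x\}.
\]
Each point of $S'$ belongs to $\Gamma$ with probability at least $m^{-N}$. So for some choice of the $\gamma_j$ we have $\sigma(\Gamma)\ge m^{-N}\sigma(S')\ge cR^{Q-1}$.

Let $x,y\in\Gamma$ be distinct, and choose $j\ge0$ with $r_j/4\le d(x,y)<r_j/2$. Since $f_j(x)\ne f_j(y)$, the index $j$ is not bad for one of the two points. Lemma \ref{l:cone}, applied at that point with $r=r_j$, gives $x^{-1}y\in C_\nu(\alpha)$. Hence $\Gamma$ is an intrinsic $\alpha$-Lipschitz graph.
\end{proof}

\section{Conclusions and discussion of the results}\label{s:end}

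In this section we apply our theorems to the boundaries of domains, and we indicate what remains open.

\subsection{Applications}

For $x\in S$ let
\[
\beta_{1}(x,r):=\inf_\Pi r^{-Q}\int_{B(x,r)}\dist(y,\Pi)\,d\sigma(y),
\]
where $\Pi$ ranges over the vertical hyperplanes and $\sigma=\Ha^{Q-1}\llcorner S$.

\begin{theorem}\label{t:beta}
Let $\Omega$ be an open subset of a Carnot group of step $s$. Suppose that $S:=\partial\Omega$ is a Semmes surface, and that the two balls of Definition \ref{def:semmes} can always be taken one in $\Omega$ and one outside $\overline\Omega$. Then for $p>2s$, $x_0\in S$ and $0<R<\diam S$:
\[
\int_0^R\int_{B(x_0,R)}\beta_1(x,r)^p\,d\sigma(x)\frac{dr}r\le C(\G,C_S,p)R^{Q-1}.
\]
\end{theorem}

\begin{proof}
We claim that $\beta_1(x,r)\le Ca_\Omega(x,2r)$. Let $H$ be a vertical half-space. If $\partial H$ misses $B(x,r)$, then $|(\Omega\triangle H)\cap B(x,r)|\ge cr^Q$, while $\beta_1(x,r)\le C$.

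Otherwise $t(y):=\dist(y,\partial H)\le2r$ on $B(x,r)$. For $y\in S\cap B(x,r)$ with $t(y)>0$, the ball $B(y,t(y)/10)$ lies on one side of $\partial H$. So it meets $\Omega\triangle H$ in measure at least $ct(y)^Q$. Choose disjoint balls $B(y_i,t(y_i)/10)$ whose $5$-fold enlargements cover all these points $y$. Then
\[
\int_{B(x,r)}t\,d\sigma\le C\sum_it(y_i)^Q\le C|(\Omega\triangle H)\cap B(x,2r)|,
\]
and the claim follows.

The set $E:=\Omega\cap B(x_0,7R)$ has perimeter at most $CR^{Q-1}$, as in the proof of Theorem \ref{th:main}(ii). By the claim, $\beta_1(x,r)\le Ca_E(y,3r)$ for $x\in S\cap B(x_0,R)$, $r<R$ and $y\in B(x,r)$. Averaging over $y$ we get
\[
\int_{B(x_0,R)}\beta_1(x,r)^p\,d\sigma(x)\le Cr^{-1}\int a_E(y,3r)^p\,dy,
\]
and we conclude by \eqref{eq:strong}.
\end{proof}

\begin{corollary}
In any Carnot group, the conclusions of Theorems \ref{th:main} and \ref{t:beta} hold for entire $1$-codimensional intrinsic Lipschitz graphs, and for the boundaries of (suitable representatives of) isoperimetric sets.
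\end{corollary}

\begin{proof}
An entire graph is closed and Ahlfors regular \cite{FS}, and it is the boundary of its open epigraph. For $x$ in the graph, the cone condition places the balls $B(x\cdot(\pm r\nu/2),cr)$ on its two sides, with $c=c(\alpha)$. By a theorem of G. P. Leonardi and Rigot \cite{LR}, an isoperimetric set has a bounded open representative with Ahlfors regular boundary, which satisfies the two-sided ball condition of Theorem \ref{t:beta}.
\end{proof}

\subsection{Discussion of the results}

Theorem \ref{th:main} needs no assumption on the group. Theorems \ref{th:gl} and \ref{th:sharp} identify $2s$ as the critical exponent for the class of all groups of step $s\ge2$. For a particular group that is not free, a smaller exponent may be admissible, as the result of \cite{CLY1} for graphs in $\HH^n$, $n\ge2$, suggests.

Our method does not reach $p=2s$. Indeed, \eqref{eq:tele} counts each gap of the calibrations about $\log(1/\varepsilon)$ times. For graphs in $\HH^1$ the endpoint was obtained in \cite{CLY2}, by means of the foliated corona decompositions of \cite{NY2}. This leads to the following question.

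\begin{problem}
Does \eqref{eq:strong} hold with $p=2s$ in every Carnot group of step $s$?
\end{problem}

\appendix

\section{Sets with constant normal in free groups}\label{a:cn}

In this appendix $\G$ is free. For a measurable set $F$, let $F^+$ and $F^-$ be the supports of the Haar measure restricted to $F$ and to $\G\setminus F$. We prove the estimate used in Proposition \ref{p:count}.

\begin{theorem}\label{t:cn}
Let $\Lambda'\ge1$ and $0<\lambda\le1$, and let $F$ have constant normal $\nu$. Consider the points $y\in B(0,\Lambda')$ for which the box $y\cdot A(\nu,1,\lambda)B(0,\Lambda')$ contains some $p^+\in F^+$ and $p^-\in F^-$ with $h_\nu(p^-)-h_\nu(p^+)\ge2$. They form a set of measure at most $C(\Lambda')\lambda^{5/2}$.
\end{theorem}

If $s\le2$, sets with constant normal are vertical half-spaces \cite{FSSC}, and there are no such points. So we assume $s\ge3$, in which case $q\ge5$.

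\subsection{Compactness and higher integrability}

We fix $X:=\nu$ and write $W:=W_\nu$, $h:=h_\nu$ and $D_\lambda:=A(\nu,1,\lambda)$. Let $\mathfrak u$ be the span of the vectors $\ad_X^jY$, with $j\ge0$, $Y\in V_1$ and $Y\perp X$. The subalgebra generated by $\mathfrak u$ is invariant under $\ad_X$. Hence it is an ideal of codimension one, namely $W$. Since $D_\lambda$ acts on $\mathfrak u$ as multiplication by $\lambda$, the group $W$ is a Carnot group with first layer $\mathfrak u$, dilations $D_\lambda$ and homogeneous dimension $q$. Balls $B_W$ and Hausdorff measures on $W$ refer to a Carnot--Carath\'eodory distance for this structure.

Let $\mathcal C$ be the class of sets with constant normal $X$. It is invariant under left translations and under the maps $D_\lambda$. Up to a null set, each $F\in\mathcal C$ has the form $\{w\cdot tX:t>\varphi(w)\}$ with $\varphi:W\to[-\infty,\infty]$. Therefore its perimeter measure $\mu_F=X\chi_F$ satisfies
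\begin{equation}\label{eq:graph}
\mu_F(P_\nu^{-1}(U))\le|U|_\nu\qquad\text{for every Borel set }U\subseteq W.
\end{equation}
In particular $\mathcal C$ is compact in $L^1_{\rm loc}$. For $\rho\ge0$ we define the closed set
\[
\Sigma_\rho(F):=\{w\in W:\ B_W(w,\rho)\cap F^+\ne\emptyset\ \text{ and }\ (B_W(w,\rho)\cdot X)\cap F^-\ne\emptyset\}.
\]
Since $D_\lambda X=X$, for $w\in W$ and $\lambda>0$ the set $F_{w,\lambda}:=D_{1/\lambda}(w^{-1}F)$ satisfies
\begin{equation}\label{eq:scale}
\Sigma_{\rho/\lambda}(F_{w,\lambda})=D_{1/\lambda}(w^{-1}\Sigma_\rho(F)).
\end{equation}

The next lemma is a consequence of the cone property of sets with constant normal, see \cite{BLD}.

\begin{lemma}\label{l:closed}
Suppose $F_n\to F$ in $\mathcal C$, $\rho_n\to0$, $w_n\in\Sigma_{\rho_n}(F_n)$ and $w_n\to w$. Then $w\in\Sigma_0(F)$.
\end{lemma}

\begin{proof}
It is enough to show that a limit $p$ of points $p_n\in F_n^+$ belongs to $F^+$. The statement for $F^-$ then follows by passing to complements.

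Let $\mathcal S^\circ$ be the interior of $\mathcal S_\nu$. By Fubini's theorem, $\chi_{F_n}(y')\ge\chi_{F_n}(y)$ for almost all pairs with $y^{-1}y'\in\mathcal S^\circ$. These pairs form an open set, so $p_n\mathcal S^\circ$ does not meet $F_n^-$. For each $t>0$, the ball $p\cdot\delta_tB(g_\nu,1/2)$ lies in $p_n\mathcal S^\circ$ for large $n$. Thus it is contained in $F_n$, and hence in $F$, up to a null set. Letting $t\to0$ we get $p\in F^+$.
\end{proof}

It was observed in \cite{AKL} that commutators with an invariant direction produce new derivatives of $\chi_F$ that are measures. We need to know that their densities are integrable to a power larger than $2$.

\begin{lemma}\label{l:poly}
Let $F\in\mathcal C$, and let $Z\in\mathfrak g$ satisfy $Z\chi_F=0$. Then $[Z,X]\chi_F=f\mu_F$ for some $f\in L^{5/2}_{\rm loc}(\mu_F)$.
\end{lemma}

\begin{proof}
We can assume $Z\ne0$. By induction $Z^k\mu_F=(\ad_Z^kX)\chi_F$, and so $Z^s\mu_F=0$. Choose global coordinates $(y,t)$ on $\G$ in which $Z=\partial_t$ and the Haar measure is Lebesgue measure, see \cite[\S1.2]{CG}. Then $\mu_F=\sum_{k<s}m_k\otimes t^kdt$ for some distributions $m_k$ in the variable $y$. Testing with functions of $t$ dual to the monomials shows that the $m_k$ are Radon measures. With $m:=\sum|m_k|$ we get
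\[
\mu_F=P_y(t)\,dt\,dm(y),\qquad[Z,X]\chi_F=Z\mu_F=P_y'(t)\,dt\,dm(y).
\]
Here $P_y$ is, for $m$-almost every $y$, a non-zero and non-negative polynomial of degree less than $s$. So $f=P_y'/P_y$, and it suffices to prove that for such a polynomial $P$ and for $T>0$:
\begin{equation}\label{eq:poly}
\int_{-T}^T|P'/P|^{5/2}P\,dt\le C(T)\int_{-T}^TP\,dt.
\end{equation}
Normalise the last integral to $1$. Then $|P'|,|P''|\le C'$ on $[-T-1,T+1]$, where $C'$ depends on $T$ and $s$. For $|t|\le T$, Taylor's formula gives
\[
0\le P\big(t-P'(t)/C'\big)\le P(t)-P'(t)^2/(2C'),
\]
which is Glaeser's inequality $(P')^2\le2C'P$ \cite{Gl}. If $z_i$ are the complex roots of $P$, we deduce that on $[-T,T]$
\[
|P'/P|^{5/2}P\le2C'|P'/P|^{1/2}\le2C'\sum_i|t-z_i|^{-1/2}.
\]
Integrating proves \eqref{eq:poly}.
\end{proof}

\subsection{Dimension reduction}

We apply Federer's argument \cite{Fed70} with the dilations $D_\lambda$. As in \cite{AKL}, each blow-up gains invariant directions.

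\begin{proposition}\label{p:dim}
Let $d:=q-5/2$. Then $\Ha^d(\Sigma_0(F))=0$ for every $F\in\mathcal C$.
\end{proposition}

\begin{proof}
Let $\mathcal C_j$ be the class of those $F\in\mathcal C$ for which $(\ad_X^iY)\chi_F=0$ for all $i\le j$ and all $Y\in V_1$ with $Y\perp X$. Then $\mathcal C_0=\mathcal C$. The sets in $\mathcal C_{s-1}$ are invariant under $W$. So they are half-spaces $\{h>t\}$, and their $\Sigma_0$ is empty. We argue by descending induction on $j$. Suppose the statement holds in $\mathcal C_{j+1}$, and that some $F\in\mathcal C_j$ has $\Ha^d(\Sigma_0(F))>0$.

Let $Z:=\ad_X^jY$, with $Y$ in a fixed basis of $X^\perp\subseteq V_1$, and let $f$ be given by Lemma \ref{l:poly}. For an integer $T\ge1$ and a Borel set $U\subseteq W$ define
\[
m_T(U):=\int_{U\cdot[-T,T]X}|f|^{5/2}d\mu_F.
\]
This measure is locally finite, and it is absolutely continuous by \eqref{eq:graph}. The set where its upper $d$-density is positive is Haar-null, by Lebesgue's theorem. It is therefore $m_T$-null, and so $\Ha^d$-null by \cite[2.10.19(3)]{Fed}. Moreover, by \cite[2.10.19(2)]{Fed}, the Hausdorff content $\Ha^d_\infty$ of $\Sigma_0(F)$ has positive upper density at $\Ha^d$-almost every point of $\Sigma_0(F)$. Hence we can find $w\in W$ and $\rho_n\to0$ such that, for all these $Y$ and $T$:
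\begin{equation}\label{eq:point}
\lim_{\rho\to0}\rho^{-d}m_T(B_W(w,\rho))=0,\qquad\inf_n\rho_n^{-d}\,\Ha^d_\infty\big(\Sigma_0(F)\cap B_W(w,\rho_n)\big)>0.
\end{equation}
Along a subsequence, $F_n:=F_{w,\rho_n}$ converges to some $F'\in\mathcal C_j$. Let $\mathcal K:=B_W(0,T)\cdot[-T,T]X$. Since $[Z,X]\in\mathfrak u$, a change of variables, H\"older's inequality and \eqref{eq:graph} give
\[
\big|[Z,X]\chi_{F_n}\big|(\mathcal K)=\rho_n^{1-q}\int_{w\cdot D_{\rho_n}\mathcal K}|f|\,d\mu_F\le C(T)\Big(\rho_n^{-d}\,m_T\big(B_W(w,T\rho_n)\big)\Big)^{2/5}\longrightarrow0.
\]
So $F'\in\mathcal C_{j+1}$, and the compact set $\Sigma_0(F')\cap B_W(0,1)$ is $\Ha^d$-null. It has open neighbourhoods of arbitrarily small $\Ha^d_\infty$-content. By Lemma \ref{l:closed}, each of them contains $\Sigma_0(F_n)\cap B_W(0,1)$ for large $n$. In view of \eqref{eq:scale}, this contradicts the second condition in \eqref{eq:point}.
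\end{proof}

Compactness turns this statement into a uniform estimate.

\begin{proposition}\label{p:mink}
For all $F\in\mathcal C$ and $0<\rho\le1$ we have $|\Sigma_\rho(F)\cap B_W(0,1)|_\nu\le C\rho^{5/2}$.
\end{proposition}

\begin{proof}
For each $F$, the set $\Sigma_0(F)\cap B_W(0,1)$ is covered by the interiors of finitely many balls $B_W(w_i,r_i)$ with $r_i\le1/2$ and $\sum r_i^d\le1$. By Lemma \ref{l:closed}, the same balls cover $\Sigma_\rho(F')\cap B_W(0,1)$ for $F'$ near $F$ and $\rho$ small. Since $\mathcal C$ is compact, there is $\rho_0>0$ such that for every $F\in\mathcal C$ the set $\Sigma_{\rho_0}(F)\cap B_W(0,1)$ has such a cover with all $r_i\ge\rho_0$.

Let $\Theta(\rho):=\sup_{F\in\mathcal C}\rho^{-5/2}|\Sigma_\rho(F)\cap B_W(0,1)|_\nu$. For $\rho\le\rho_0$, \eqref{eq:scale} gives
\[
|\Sigma_\rho(F)\cap B_W(0,1)|_\nu\le\sum_ir_i^q\,(\rho/r_i)^{5/2}\,\Theta(\rho/r_i)\le\rho^{5/2}\sup_{[2\rho,1]}\Theta.
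\]
Hence $\Theta(\rho)\le\sup_{[2\rho,1]}\Theta$ for $\rho\le\rho_0$. By iteration, $\Theta\le\sup_{[\rho_0,1]}\Theta<\infty$ on $(0,1]$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:cn}]
In this proof constants depend also on $\Lambda'$. Let $y,p^\pm$ be as in the statement. There is an integer $k$ with $|k|\le2\Lambda'$ such that $h(p^+)\le k$ and $k+1\le h(p^-)$. It is enough to treat each $k$ separately. After a left translation by $-kX$, we can assume that $k=0$ and $\|y\|\le3\Lambda'$.

Write $y=w\cdot tX$ and $p^\pm=w^\pm\cdot t^\pm X$. Since
\[
y\cdot D_\lambda(w'\cdot t'X)=w\cdot D_\lambda\big(tX\cdot w'\cdot(-tX)\big)\cdot(t+t')X,
\]
we have $w^\pm\in B_W(w,C\lambda)$. The set $F^+$ is stable under right multiplication by positive multiples of $X$, and $F^-$ under negative ones. As $t^+\le0$ and $t^-\ge1$, we get $w^+\in F^+$ and $w^-\cdot X\in F^-$. Thus $w\in\Sigma_{C\lambda}(F)$.

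Now $t$ is bounded, and $w$ ranges in a set covered by $C$ unit balls of $W$. If $C\lambda\le1$, the conclusion follows from Proposition \ref{p:mink}, applied to left translates of $F$. Otherwise it is trivial.
\end{proof}

\section{Sharpness of the exponent}\label{a:sharp}

In this appendix we prove Theorem \ref{th:sharp}. The idea of inserting long and low bumps at separated scales is due to Naor and Young \cite{NY2}, who used it in $\HH^1$.

Let $\G$ be free of step $s\ge2$. We use the symbols $X,W,h,D_L$ as in Appendix \ref{a:cn}. Since $a_E\le1$, we can assume $1\le p<2s$. Denote by $J(E)$ the left-hand side of \eqref{eq:strong}, and suppose by contradiction that
\[
C_*:=\sup\{J(E)/\Per(E):E\text{ non-empty, bounded and open, with smooth boundary}\}<\infty.
\]
For $\varphi\in C_c^\infty(W)$ with $0\le\varphi\le1$, let $F_\varphi:=\{w\cdot tX:t>\varphi(w)\}$. Let $\mathcal E(\varphi)$ be the perimeter of $F_\varphi$ minus that of $\{h>0\}$, both computed in a sufficiently large ball.

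\begin{lemma}\label{l:insert}
We have $J(F_\varphi)\le C_*\,\mathcal E(\varphi)$.
\end{lemma}

\begin{proof}
Multiplying $\varphi$ by a slowly varying cut-off in $t$, we can write $F_\varphi=\{h>g\}$ with $g\in C_c^\infty(\G)$ and $X(h-g)\ge1/2$. Take $T\ge1$ so large that $g$ is supported in $B(0,T)$. Let $J_T$ be the part of $J$ that comes from $x\in B(0,T)$ and $1/T\le r\le T$. It is continuous under convergence in $L^1(B(0,2T))$. If the lemma is false, then $\gamma:=J_T(F_\varphi)-C_*\mathcal E(\varphi)>0$ for some such $T$.

Let $E=\{f>0\}$ be bounded, with $f$ smooth and $df\ne0$ on $\{f=0\}$. The perimeter gives no mass to the set where $\nabla f=0$. So there is a compact $\mathcal K\subseteq\partial E$ that carries half of $\Per(E)$ and on which $\nabla f\ne0$. For small $\lambda$, take a maximal family of disjoint balls $B(x_i,2T\lambda)$, $i=1,\dots,n$, centred on $\mathcal K$. Let $O_i$ be an orthogonal map sending $X$ to $\nabla f(x_i)/|\nabla f(x_i)|$, and let $\Psi_i(z):=x_i\cdot\delta_\lambda O_iz$. As $\lambda\to0$,
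\[
\frac{f\circ\Psi_i}{\lambda|\nabla f(x_i)|}\longrightarrow h\qquad\text{in the Euclidean }C^1_{\rm loc}\text{ topology, uniformly in }i.
\]
Hence for small $\lambda$ each ball $B(x_i,4T\lambda)$ carries perimeter at most $C(T\lambda)^{Q-1}$. These balls cover $\mathcal K$, so $n\lambda^{Q-1}\ge c(T)\Per(E)$, with $c(T)$ independent of $E$.

For small $\lambda$ the set
\[
E_\lambda:=\Big\{f>\sum_i\lambda|\nabla f(x_i)|\,g\circ\Psi_i^{-1}\Big\}
\]
is bounded and smooth, and $\Per(E_\lambda)=\Per(E)+n\lambda^{Q-1}(\mathcal E(\varphi)+o(1))$. The radii $r\le T\lambda$ contribute at least $n\lambda^{Q-1}(J_T(F_\varphi)-o(1))$ to $J(E_\lambda)$. Since $|E_\lambda\triangle E|\to0$, Fatou's lemma shows that the radii $r>T\lambda$ contribute at least $J(E)-o(1)$. From $J(E_\lambda)\le C_*\Per(E_\lambda)$ we obtain, in the limit,
\[
J(E)\le\big(C_*-c(T)\gamma/2\big)\Per(E).
\]
As $E$ was arbitrary, this contradicts the definition of $C_*$.
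\end{proof}

\begin{proof}[Proof of Theorem \ref{th:sharp}]
Take a unit vector $Y\perp X$, and let $Z:=\ad_X^{s-1}Y$. This vector is non-zero and central, and $D_LZ=LZ$. Choose a bounded open set $O\subseteq W$ and a function $\varphi$ as above, with $\varphi=1$ on $O$ and $\varphi=0$ on $O\cdot Z$. For large $L$ let $\varphi_L:=\varphi\circ D_{1/L}$ and $F:=F_{\varphi_L}=D_LF_\varphi$.

The horizontal gradient of $h-\varphi\circ P_X$ at the point $w\cdot\varphi(w)X$ has the form $X+\zeta(w)$, where $\zeta\perp X$ is bounded and compactly supported. Therefore
\begin{equation}\label{eq:cost}
\mathcal E(\varphi_L)=L^q\int_W\Big(\sqrt{1+L^{-2}|\zeta|^2}-1\Big)\,dw\le CL^{q-2}.
\end{equation}

Let $U:=D_L(O)\cdot(0,1)X$ and $\rho:=\|LZ\|=cL^{1/s}$. If $y\in U$, then $y\notin F$ and $y\cdot LZ\in F$. Vertical half-spaces are invariant under $LZ$. So for each such half-space $H$, one of these two points lies in $F\triangle H$. It follows that
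\[
a_F(x,r)\ge c\rho^{-Q}|U\cap B(x,\rho)|\qquad\text{for all }x\in\G\text{ and }2\rho\le r\le4\rho.
\]
The integral in $x$ of the right-hand side is at least $cL^q$. By \eqref{eq:shrink}, the right-hand side vanishes outside $D_L(O')\cdot[-2\rho,2\rho]X$, for some bounded $O'\subseteq W$ independent of $L$. This set has measure $C\rho L^q$. H\"older's inequality gives $\int a_F(x,r)^pdx\ge cL^q\rho^{1-p}$, and hence
\[
J(F)\ge cL^q\rho^{-p}=cL^{q-p/s}.
\]
By Lemma \ref{l:insert} and \eqref{eq:cost}, $L^{2-p/s}\le CC_*$ for all large $L$. This is impossible, since $p<2s$.
\end{proof}

\begin{thebibliography}{99}\small

\bibitem{AKL} L. Ambrosio, B. Kleiner, E. Le Donne, \emph{Rectifiability of sets of finite perimeter in Carnot groups: existence of a tangent hyperplane}, J. Geom. Anal. 19 (2009), 509--540.

\bibitem{BLD} C. Bellettini, E. Le Donne, \emph{Sets with constant normal in Carnot groups: properties and examples}, Comment. Math. Helv. 96 (2021), 149--198.

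\bibitem{CKN} J. Cheeger, B. Kleiner, A. Naor, \emph{Compression bounds for Lipschitz maps from the Heisenberg group to $L_1$}, Acta Math. 207 (2011), 291--373.

\bibitem{CFO} V. Chousionis, K. F\"assler, T. Orponen, \emph{Intrinsic Lipschitz graphs and vertical $\beta$-numbers in the Heisenberg group}, Amer. J. Math. 141 (2019), 1087--1147.

\bibitem{CLY1} V. Chousionis, S. Li, R. Young, \emph{The strong geometric lemma for intrinsic Lipschitz graphs in Heisenberg groups}, J. Reine Angew. Math. 784 (2022), 251--274.

\bibitem{CLY2} V. Chousionis, S. Li, R. Young, \emph{The strong geometric lemma in the Heisenberg group}, arXiv preprint, 2023.

\bibitem{CG} L. Corwin, F. P. Greenleaf, \emph{Representations of nilpotent Lie groups and their applications, Part I}, Cambridge University Press, 1990.

\bibitem{Dav} G. David, \emph{Morceaux de graphes lipschitziens et int\'egrales singuli\`eres sur une surface}, Rev. Mat. Iberoamericana 4 (1988), 73--114.

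\bibitem{DJ} G. David, D. Jerison, \emph{Lipschitz approximation to hypersurfaces, harmonic measure, and singular integrals}, Indiana Univ. Math. J. 39 (1990), 831--845.

\bibitem{DS1} G. David, S. Semmes, \emph{Analysis of and on uniformly rectifiable sets}, Amer. Math. Soc., 1993.

\bibitem{DS2} G. David, S. Semmes, \emph{Quantitative rectifiability and Lipschitz mappings}, Trans. Amer. Math. Soc. 337 (1993), 855--889.

\bibitem{DLMV} S. Don, E. Le Donne, T. Moisala, D. Vittone, \emph{A rectifiability result for finite-perimeter sets in Carnot groups}, Indiana Univ. Math. J. 71 (2022); arXiv:1912.00493.

\bibitem{FOR} K. F\"assler, T. Orponen, S. Rigot, \emph{Semmes surfaces and intrinsic Lipschitz graphs in the Heisenberg group}, Trans. Amer. Math. Soc. 373 (2020), 5957--5996.

\bibitem{Fed} H. Federer, \emph{Geometric measure theory}, Springer, 1969.

\bibitem{Fed70} H. Federer, \emph{The singular sets of area minimizing rectifiable currents with codimension one and of area minimizing flat chains modulo two with arbitrary codimension}, Bull. Amer. Math. Soc. 76 (1970), 767--771.

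\bibitem{FoSt} G. B. Folland, E. M. Stein, \emph{Hardy spaces on homogeneous groups}, Princeton University Press, 1982.

\bibitem{FS} B. Franchi, R. Serapioni, \emph{Intrinsic Lipschitz graphs within Carnot groups}, J. Geom. Anal. 26 (2016), 1946--1994.

\bibitem{FSSC} B. Franchi, R. Serapioni, F. Serra Cassano, \emph{On the structure of finite perimeter sets in step 2 Carnot groups}, J. Geom. Anal. 13 (2003), 421--466.

\bibitem{GN} N. Garofalo, D.-M. Nhieu, \emph{Isoperimetric and Sobolev inequalities for Carnot--Carath\'eodory spaces and the existence of minimal surfaces}, Comm. Pure Appl. Math. 49 (1996), 1081--1144.

\bibitem{Gl} G. Glaeser, \emph{Racine carr\'ee d'une fonction diff\'erentiable}, Ann. Inst. Fourier 13 (1963), 203--210.

\bibitem{Jo} P. W. Jones, \emph{Lipschitz and bi-Lipschitz functions}, Rev. Mat. Iberoamericana 4 (1988), 115--121.

\bibitem{LR} G. P. Leonardi, S. Rigot, \emph{Isoperimetric sets on Carnot groups}, Houston J. Math. 29 (2003), 609--637.

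\bibitem{Mer} A. Merlo, \emph{Marstrand--Mattila rectifiability criterion for $1$-codimensional measures in Carnot groups}, Anal. PDE 16 (2023), 927--996. Section numbers refer to the 2020 preprint, arXiv:2007.03236.

\bibitem{NY1} A. Naor, R. Young, \emph{Vertical perimeter versus horizontal perimeter}, Ann. of Math. 188 (2018), 171--279.

\bibitem{NY2} A. Naor, R. Young, \emph{Foliated corona decompositions}, Acta Math. 229 (2022), 55--200.

\bibitem{Sem} S. Semmes, \emph{A criterion for the boundedness of singular integrals on hypersurfaces}, Trans. Amer. Math. Soc. 311 (1989), 501--513.

\end{thebibliography}

\end{document}
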